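# On the purity threshold of the free Potts measure on random trees with many states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the temperature at which the free boundary condition Gibbs measure of the ferromagnetic $q$-state Potts model on a random tree stops being extremal. The answer is asymptotically exact as $q\to\infty$, for all sizes of the mean offspring number $d$. Let $\lambda_c$ be the critical second eigenvalue. On a fixed tree, $d\lambda_c=1+(\gamma+o(1))\log d/\log q$, where $\gamma\approx2.54$ is a universal constant given by a Bessel integral. For $d=q^{\alpha+o(1)}$ with $0<\alpha<1$, $d\lambda_c$ converges to the mean at which a Poisson Galton–Watson tree first contains a subtree with isoperimetric constant $\alpha/(1-\alpha)$. For larger $d$ the threshold is set by the channel capacity. In the middle range we also find the exact weak recovery threshold of the stochastic block model.

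## 1 Introduction

A ferromagnet on a tree has two transitions. At the first, a constant boundary condition begins to be felt at the root. At the second, this happens for a boundary condition sampled from the free measure, and the free measure stops being pure (extremal). The second transition is also the threshold of the reconstruction problem. There a symbol is sent from the root through noisy edges, and one asks whether distant symbols retain information about it.

Let $d$ be the mean number of children and $\lambda$ the second eigenvalue of the channel. Reconstruction is possible if $d\lambda^2>1$ [12], and for the Ising model this Kesten–Stigum bound is exact [3, 8]. Formentin and Külske [9] proved purity for the Potts model on random trees by contracting a symmetrized boundary entropy. For $q=3,4$ they came within a few percent of the Kesten–Stigum bound. The bound is now known to be exact for these two values, at large degree by [19, 16] and on all regular and Poisson trees by the preprints [17].

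For $q\ge5$ the bound is not exact [19]. The true threshold has been accessible by simulation [14], and in the limit $d\to\infty$ at fixed $q$ [19]. We determine it in the limit $q\to\infty$, whatever the relation between $d$ and $q$.

### 1.1 The Potts model

The free Potts measure at inverse temperature $\beta$ gives weight $e^{2\beta}$ to each edge with equal spins in $\{1,\dots,q\}$. Put
$$\lambda=\frac{e^{2\beta}-1}{e^{2\beta}+q-1}.$$
To sample the measure on a tree with root $o$, declare each edge *open* with probability $\lambda$ and give the open clusters independent uniform colours. Call the result $\sigma$.

*Reconstruction* holds if the spins at level $n$ do not become independent of $\sigma_o$ as $n\to\infty$. This is the standard criterion for non-extremality [15]. It is monotone in $\lambda$, since a smaller $\lambda$ can be simulated by applying uniform colour permutations below randomly chosen edges.

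### 1.2 Random trees

Let $T$ be a Galton–Watson tree with offspring variable $N$ of mean $d$. The law of $N$ may depend on $q$. We assume that, for a fixed constant $K$,
$$d\ge1+1/K,\qquad \mathbb E\,e^{N/(Kd)}\le2. \tag{1.1}$$
This covers regular and Poisson trees, and every fixed supercritical law with an exponential moment. Let $\lambda_c$ be the supremum of the $\lambda$ for which the free measure is extremal on almost every tree.

### 1.3 The threshold for extremality on random trees

Write $[x]=\min(1,\max(0,x))$. For $h>0$ and an integer-valued $B$, consider the equation in law
$$\xi\overset{d}{=}[\xi_1+\dots+\xi_B-h], \tag{1.2}$$
where the $\xi_i$ are independent copies of $\xi$, independent of $B$. Let $c_*(h)$ be the infimum of the $c$ for which (1.2) has a nonzero solution when $B$ is Poisson$(c)$.

With $J_1$ the Bessel function, let $\gamma$ be the infimum of the $r>0$ such that, for some $\varphi\in(0,\pi)$,
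$$\int_0^r e^{-y\cos\varphi}\,\frac{J_1(y\sin\varphi)}{y}\,dy=\tan\frac\varphi2. \tag{1.3}$$
Numerically $\gamma\approx2.54$; this value is not used in the proofs. Finally put $\psi(x)=x\log x-x+1$.

**Theorem 1.1.** *Let $q\to\infty$ and assume (1.1).*

*(a) If $\log d=o(\log q)$, in particular if the offspring law is fixed, then*
$$d\lambda_c=1+(\gamma+o(1))\frac{\log d}{\log q}.$$

*(b) If $\log d/\log q\to\alpha\in(0,1)$ and $N/d\to1$ in probability, then*
$$d\lambda_c\to c_*\Big(\frac{\alpha}{1-\alpha}\Big).$$

*(c) If $\liminf\log d/\log q\ge1$ and $N/d\to1$ in probability, then*
$$d\,\psi(1+q\lambda_c)\sim q\log q.$$

For regular and Poisson trees, every sequence of degrees bounded away from $1$ has a subsequence in one of these cases.

**Remark.** Equation (1.2) has a geometric meaning. It has a nonzero solution exactly when, with positive probability, the tree with offspring $B$ contains a subtree in which every finite set $A$ has at least $h|A|$ children outside $A$.

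In one direction, sum the recursion over $A$ within the set where the solution is positive. Conversely, on such a subtree consider $v\mapsto\min(1,\inf_A(|\partial A|-h|A|))$. Here $A$ runs over finite connected sets with top vertex $v$, and $\partial A$ denotes the children outside $A$. This function solves the recursion and cannot vanish identically.

So purity is lost when the open clusters become *sufficiently non-amenable*.

**Remark.** For integer $h$, the largest solution of (1.2) takes values in $\{0,1\}$. Hence
$$c_*(h)=\min_{x>0}\frac{x}{\mathbb P(\mathrm{Poisson}(x)\ge h+1)},$$
which is the threshold for the $(h+2)$-core of a random graph [18]. For example, $d\lambda_c\to3.3509\ldots$ when $d\sim\sqrt q$.

Random trees describe sparse random graphs locally, and there is a parallel result for such graphs. In the stochastic block model, $n$ vertices get independent uniform labels $\sigma_v\in\{1,\dots,q\}$. Two vertices are joined with probability $\frac dn(1-\lambda+q\lambda\mathbf 1\{\sigma_u=\sigma_v\})$. *Weak recovery* is possible if some estimator gets a fraction $1/q+\varepsilon$ of the labels right, up to a permutation, with probability not tending to zero. Here $\varepsilon>0$, and $n\to\infty$ with $q,d,\lambda$ fixed.

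Let $e(S)$ be the number of edges inside a vertex set $S$. In $G(n,c/n)$, the quantity $\max_S e(S)/|S|$ converges in probability to a constant $\varrho(c)$ [1]. The function $\varrho$ is continuous and strictly increasing on $[1,\infty)$, with $\varrho(1)=1$ [7].

**Theorem 1.2.** *Let $q\to\infty$ with $\log d/\log q\to\alpha\in(0,1)$ and $d\lambda\to c>1$. For all large $q$, weak recovery is possible if $\varrho(c)>1/(1-\alpha)$, and impossible if $\varrho(c)<1/(1-\alpha)$.*

We now compare with earlier work. Mossel [15] showed that $d\lambda_c\to1$ on a fixed regular tree, and Lee [13] studies this first order threshold with noisy leaves. The entropy contraction method of [9] and of Gu and Polyanskiy [10] gives lower bounds on $\lambda_c$. In the form of Lemma 2.1(iii), it gives $1$ in place of $\gamma$ in (a) and $1/(1-\alpha)$ in place of $c_*$ in (b). It is sharp in (c), which is the easy case. For the block model with many classes, bounds with non-matching constants in our range are in [2, 5].

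Several ingredients come from elsewhere:

- Reconstruction through monochromatic subtrees goes back to [15].
- Equation (1.2) is the load balancing recursion of Hajek [11] and of Anantharam and Salez [1].
- Its limit as $h\to0$ is a capped version of the Derrida–Retaux model [6].
- Truncating a second moment by the densest subgraph follows Ding and Du [7], who did this for correlated random graphs.

The main step here is to show that *every* nontrivial fixed point of the exact Potts recursion yields a nonzero solution of the limiting one. A comparison between the two halves of the symmetrized entropy of [9] keeps the fixed point from vanishing in the limit.

## 2 Proof

Throughout, $0<\lambda<1$ and $c=d\lambda$. Constants $C$ do not depend on $q$. Let $B$ be the number of open edges at the root, and $\vartheta$ the probability that the open cluster of the root is infinite.

Write $\mathbb E_0$ for expectation with a uniform root spin, and $\mathbb E$ for expectation given $\sigma_o=1$. By backward martingale convergence the limit
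$$L(a)=\lim_n q\,\mathbb P_0(\sigma_o=a\mid T,\ \text{spins at level }n)$$
exists. Reconstruction means that $L\not\equiv1$. If $L_1,\dots,L_N$ are the corresponding vectors at the children, then
$$L(a)=\frac1Z\prod_{i}\ell_i(a),\qquad \ell_i(a)=1+\lambda(L_i(a)-1),\qquad Z=\frac1q\sum_b\prod_i\ell_i(b). \tag{2.1}$$
We abbreviate $L=L(1)$ and $\ell_i=\ell_i(1)$, and write $\ell$ for a generic $\ell_i$.

By Bayes' rule, $\mathbb Ef(L)=\mathbb E_0[Lf(L)]$. Given $N$ and $\sigma_o=1$, the vectors $\ell_i(\cdot)$ are independent, with density $\ell_i(1)$ relative to their $\mathbb P_0$-law. Let $\mathbb E_\otimes$ make these vectors independent given $N$, each with its $\mathbb P_0$-law. Since $Z$ is symmetric in the colours,
$$\mathbb Ef(Z)=\mathbb E_\otimes[Zf(Z)]. \tag{2.2}$$

Put $\chi(x)=x-1-\log x$. Then $\psi(x)+\chi(x)=(x-1)\log x$ is the function used in [9]. We keep its two parts separate and define
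$$I=\mathbb E_0\psi(L),\qquad u=d\,\mathbb E_0\chi(\ell)=-d\,\mathbb E_0\log \ell.$$
Both are positive exactly when reconstruction holds. The quantity $I$ is the limiting mutual information between root and boundary.

**Lemma 2.1.**

*(i) $I\le d\,\mathbb E_0\psi(\ell)$ and $u\log(1/\lambda)\le(c-1)I$.*

*(ii) $I\le\vartheta\log q$ and $\mathbb E_0|\ell-1|\le2\lambda\vartheta$.*

*(iii) If $I>0$, then $d\,\psi(1+\lambda(q-1))\ge\psi(q)$.*

**Proof.** (i) By (2.1), $I=\mathbb E\log L=d\,\mathbb E_0\psi(\ell)-\mathbb E\log Z$. By (2.2) and Jensen's inequality, $\mathbb E\log Z\ge0$.

Next, the derivative of $\psi(1+sy)/s$ in $s$ is $\chi(1+sy)/s^2$. By convexity, $\chi(1+sy)/s$ increases in $s$. Integrating over $[\lambda,1]$ gives
$$\psi(1+\lambda y)\le\lambda\psi(1+y)-\log(1/\lambda)\,\chi(1+\lambda y).$$
Take $y=L-1$ and expectations.

(ii) If the open cluster of the root does not reach level $n$, the spins there are independent of $\sigma_o$. This gives $I\le\vartheta\log q$ and $\mathbb E_0|L-1|\le2\vartheta$.

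(iii) The functions $\psi(1+\lambda(x-1))$ and $\psi(x)$ vanish to second order at $1$. The ratio of their second derivatives is $\lambda^2x/(1+\lambda(x-1))$, which increases. By the monotone form of l'Hôpital's rule, the ratio of the functions increases too. Now use $L\le q$ and (i). ∎

We also need two standard facts for $c\downarrow1$. By (1.1), the factorial moments of $B$ are then bounded, and the second is at least $c^2(1-1/d)$. Let $\phi$ be the generating function of $B$. Taylor expansion in $\phi(1-\vartheta)=1-\vartheta$ gives
$$\vartheta\asymp c-1,\qquad 1-\phi'(1-\vartheta)\sim c-1. \tag{2.3}$$
The *backbone* consists of the vertices of the root cluster that have an infinite open line of descent. Given survival, it is a Galton–Watson tree without leaves. A backbone vertex has exactly one backbone child with probability $\phi'(1-\vartheta)$.

### 2.1 Recursions for the open cluster

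The right side of (1.2) is monotone and continuous in the $\xi_i$. Running the recursion from boundary values $1$ at level $n$, and letting $n\to\infty$, gives the *maximal solution*. It stochastically dominates every *subsolution*, that is, every law on $[0,1]$ dominated by its own image.

The same applies to the continuous analogue
$$X\overset d=(Y-\tau)^+,\qquad Y=(X_1+X_2)\wedge1, \tag{2.4}$$
where $\tau$ is an independent exponential variable of rate $r$.

**Lemma 2.2.** *The infimum of the $r$ for which (2.4) has a nonzero solution is $\gamma$.*

**Proof.** Let $X$ be a nonzero solution, and write $p=\mathbb P(X>0)=\sin^2(\varphi/2)$ with $0<\varphi<\pi$. On $(0,1)$, $X$ has the density $f(x)=\mathbb E[re^{-r(Y-x)};Y>x]$, and $Y$ has the density $f_Y=f*f+2(1-p)f$. Hence
$$f'=rf-rf_Y,\qquad f(0)=r(\mathbb P(Y>0)-p). \tag{2.5}$$
Equivalently, $f'=-r\cos\varphi\, f-r\,f*f$ with $f(0)=\frac r4\sin^2\varphi$. By Gronwall's lemma this has at most one bounded solution.

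Write $f(x)=e^{-rx\cos\varphi}k(x)$ and $a=r\sin\varphi$. The Laplace transform of $k$ must solve $s\hat k+r\hat k^2=a^2/(4r)$, so $\hat k=(\sqrt{s^2+a^2}-s)/(2r)$. Therefore
$$f(x)=e^{-rx\cos\varphi}\,\frac{\sin\varphi\;J_1(rx\sin\varphi)}{2x}. \tag{2.6}$$
The condition $\int_0^1f=p$ is exactly (1.3).

Conversely, suppose that (1.3) holds with $r\le3$. Then (2.6) is nonnegative, because the first positive zero of $J_1$ exceeds $3$. It therefore defines a law on $[0,1]$, with an atom $1-p$ at $0$.

Let $\tilde f$ be the density on $(0,1)$ of its image under (2.4), and put $\tilde p=\int_0^1\tilde f$. The pair $(\tilde f,\tilde p)$ satisfies (2.5) with the same $Y$. So $\tilde f-f=Ae^{rx}$, where $A=-r(\tilde p-p)=-A(e^r-1)$. Thus $A=0$.

Finally, the power series of $J_1$ gives $\int_0^3J_1(y)\,dy/y>1$. Taking $\varphi=\pi/2$ shows that $\gamma<3$, so the restriction $r\le3$ is harmless. ∎

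**Lemma 2.3.** *Suppose that $h\to0$ and $(c-1)/h\to r_2>\gamma$. Then the maximal solution of (1.2) eventually satisfies $\mathbb E\xi\ge h/C$.*

**Proof.** Choose $r<r_1<r_2$ such that (2.4) has a nonzero solution $X$ at rate $r$. Run the recursion on the backbone only, keeping at most two children at each vertex. This can only lower the values.

Let $G$ be the number of single-child steps before the first branching. By (2.3), $hG$ is eventually dominated by an exponential variable $\tau_1$ of rate $r_1$. It therefore suffices to show that $X$ is dominated by
$$X'=\big((X_1+X_2-h)\wedge1-\tau_1\big)^+.$$
Indeed, iterating over successive branchings then gives $\mathbb E\xi\ge\vartheta\,\mathbb EX\ge h/C$.

The top $s$ of the support of $X$ satisfies $s=2s\wedge1$, so $s=1$. Also, $X$ has no atom in $(0,1]$. Thus $y\mapsto\mathbb P(X_1+X_2>y)$ is continuous on $[0,\infty)$ and positive on $[0,1]$. Uniformly in $x\in[0,1)$,
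$$\mathbb P(X'>x)=\int_x^1r_1e^{-r_1(y-x)}\,\mathbb P(X_1+X_2>y+h)\,dy\ge(1-o(1))\,\mathbb E\big[1-e^{-r_1(Y-x)^+}\big].$$
The ratio $(1-e^{-r_1y})/(1-e^{-ry})$ is bounded below by a constant larger than $1$ on $(0,1]$. So the right side is eventually at least $\mathbb E[1-e^{-r(Y-x)^+}]=\mathbb P(X>x)$. ∎

The next lemma shows that a few extra children always pay for a small increase of $h$. This needs an argument, because solutions of (1.2) have atoms.

**Lemma 2.4.** *Suppose that (1.2) has a nonzero solution $\xi$ for Poisson$(c_1)$ offspring, and let $c_2>c_1$. Then there are $h'>h$ and $\varepsilon>0$ with the following property. For every offspring law within total variation distance $\varepsilon$ of Poisson$(c_2)$, the maximal solution with parameter $h'$ has mean at least $\varepsilon$.*

**Proof.** Choose $p<1$ with $pc_2>c_1$, and split Poisson$(pc_2)$ children into a Poisson$(c_1)$ group and the rest. With positive probability the first group is empty and the values of the rest sum to more than $h+1$. So, for some $\varepsilon_0>0$, the image $\xi'$ of $\xi$ under Poisson$(pc_2)$ offspring satisfies
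$$\mathbb P(\xi'\ge z)\ge\mathbb P(\xi\ge z)+3\varepsilon_0,\qquad 0<z\le1. \tag{2.7}$$
Choose $\delta\in(0,\frac12)$, then $s>0$, then $h'>h$, so that
$$\mathbb P(0<\xi<2\delta)\le\varepsilon_0,\qquad e^{-s\delta}\le\min\big(\varepsilon_0,\tfrac{1-p}2\big),\qquad e^{s(h'-h)}\,\tfrac{1+p}2\le1.$$

Take a tree $\mathcal T$ whose offspring law is within $\varepsilon_0$ of Poisson$(c_2)$. Give its edges independent Bernoulli$(p)$ marks $\omega_i$. Start from $x=\tilde x=y=1$ at level $n$ and define, with sums over the children of $v$,
$$y_v=\Big[\sum y_i-h'\Big],\qquad\tilde x_v=\Big[\sum\omega_ix_i-h\Big],\qquad x_v=\tilde x_v\,\mathbf 1\{2\delta\le\tilde x_v\le y_v+\delta\}.$$
Note that $y$ is a function of $\mathcal T$, and that $y_v<\delta$ forces $x_v=0$.

We first show by induction that
$$\mathbb E\big[e^{s(\tilde x_v-y_v)};\ \tilde x_v>0\mid\mathcal T\big]\le1. \tag{2.8}$$
This is clear if $y_v=1$, and also if all children have $y_i<\delta$. In the remaining case, on $\{\tilde x_v>0\}$,
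$$\tilde x_v-y_v\le h'-h+\sum(\omega_ix_i-y_i).$$
The factor $\mathbb E[e^{s(\omega_ix_i-y_i)}\mid\mathcal T]$ is at most $1$ if $y_i<\delta$. It is at most $p+e^{-s\delta}\le\frac{1+p}2$ if $y_i\ge\delta$, and at least one child is of this kind. This proves (2.8).

In particular, $\mathbb P(\tilde x_v>y_v+\delta)\le\varepsilon_0$. It now follows by induction that $x_v$ dominates $\xi$. Of the margin in (2.7), one $\varepsilon_0$ pays for the change of offspring law, and one pays for each of the two cutoffs defining $x_v$. Hence $\mathbb Ey_o\ge\delta\,\mathbb P(\xi>0)$ for every $n$. ∎

### 2.2 Reconstruction from expanding subtrees

**Proposition 2.5.** *Suppose that $\limsup\log d/\log q<1$, and that $h\ge(1+\varepsilon)\log d/\log(q/d)$ for a fixed $\varepsilon>0$. If the maximal solution of (1.2) satisfies $\mathbb E\xi\ge q^{-o(1)}$, then reconstruction holds for large $q$.*

**Proof.** Put $\zeta_v=\mathbf 1\{\sigma_v=1\}$ at level $n$, and $\zeta_v=[\sum_i\zeta_i-h]$ above it, summing over *all* children. This uses only the tree and the boundary spins. If $\sigma_o=1$, then $\zeta_o$ is at least the value computed on the open cluster. So $\mathbb E\zeta_o\ge\mathbb E\xi$ for all $n$.

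To treat the other root colours, put $w=(q/d)^{1/(1+\varepsilon/2)}$ and $M_n=\mathbb E_0[w^{\zeta_o}-1\mid\sigma_o=2]$. For some fixed $\delta>0$ and all large $q$,
$$dw^{-h}\le1-\delta,\qquad dw/q\le q^{-\delta}.$$
A child of a vertex of colour $2$ has colour $1$ with probability at most $1/q$. Moreover, $w^{[S-h]}-1\le w^{-h}(w^S-1)$ for $S\ge0$. With $z=M_{n-1}+w/q$, assumption (1.1) therefore gives
$$M_n\le w^{-h}\,\mathbb E\big[(1+z)^N-1\big]\le w^{-h}\,dz\,(1+Cdz),$$
as long as $dz\le1/C$.

Fix $A$ with $(1-\delta)(1+1/A)<1$. Since $M_0=0$, induction gives $M_n\le Aw/q$ for all $n$, once $q$ is large. Hence $\mathbb E_0[\zeta_o\mid\sigma_o=2]\le Aq^{-\delta}<\frac12\mathbb E\xi$, uniformly in $n$. ∎

### 2.3 Controlling the recursion for the likelihood ratios

We consider two settings:

- **(a)** the assumptions of Theorem 1.1(a), with $c=1+r\log d/\log q$ for a fixed $r>0$;
- **(b)** the assumptions of Theorem 1.1(b), with $c>1$ fixed.

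**Proposition 2.6.** *Suppose that reconstruction holds for infinitely many $q$. In setting (a), equation (2.4) has a nonzero solution at rate $r$. In setting (b), equation (1.2) has a nonzero solution for Poisson$(c)$ offspring and $h=\alpha/(1-\alpha)$.*

We restrict to these $q$, so that $u>0$. Put
$$\Lambda=\log(\lambda q),\qquad h=\frac{\log(1/\lambda)}{\Lambda},\qquad\eta_i=\frac{\log\ell_i}{\Lambda}\,\mathbf 1\{\ell_i\ge2\}.$$
In (a) we have $h\to0$ and $(c-1)/h\to r$. In (b) we have $h\to h_0=\alpha/(1-\alpha)$. In both settings $\lambda$ is bounded away from $1$, and
$$\Lambda\asymp\log q,\qquad h\Lambda\ge1/C,\qquad c-1\le Ch,\qquad\vartheta\le Ch.$$
Since $\ell\le\lambda q+1$, we also have $\eta\le1+o(h)$. Call child $i$ *large* if $\ell_i\ge2$. Define a measure on $(0,\infty)$ by
$$\nu_q=\frac du\,\mathbb P(\eta\in\cdot\,,\ \eta>0).$$

**Lemma 2.7.** *For large $q$ we have $u\le Ch$. The measures $\nu_q$ have bounded mass, and $\int x\,d\nu_q\ge1/C$.*

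**Proof.** By Lemma 2.1(i) and (ii), $uh\Lambda\le(c-1)\vartheta\log q$, so $u\le Ch$.

For $x\ge2$ we have $x\le C\chi(x)$. Hence $d\,\mathbb P(\ell\ge2)=d\,\mathbb E_0[\ell;\ell\ge2]\le Cu$, which bounds the mass.

Finally, $\psi(x)\le C\chi(x)+x\log x\,\mathbf 1\{x\ge2\}$. So Lemma 2.1(i) gives
$$uh\Lambda\le(c-1)\big(Cu+\Lambda\,d\,\mathbb E\eta\big).$$
Since $c-1\le Ch$ and $\Lambda\to\infty$, this yields $u\le C\,d\,\mathbb E\eta$. ∎

Let $\mathcal G$ be the class of nondecreasing continuous functions on $\mathbb R$ that vanish on $(-\infty,\delta]$ for some $\delta>0$, are $C^1$ on $(-\infty,1]$, and are constant on $[1,\infty)$.

**Lemma 2.8.** *For every $g\in\mathcal G$,*
$$d\,\mathbb Eg(\eta)\le c\,\mathbb Eg\Big(\sum_{i\le N}\eta_i-h\Big)+o(uh). \tag{2.9}$$

**Proof.** The function $x\mapsto x\,g(\log x/\Lambda)$ is Lipschitz, uniformly in $q$, and vanishes for $x\le e^{\delta\Lambda}$. Under $\mathbb P_0$ we can write $\ell=1+\lambda(L-1)$, so $0\le\ell-\lambda L\le1$. Also $d\,\mathbb P_0(\ell\ge e^{\delta\Lambda})\le Cue^{-\delta\Lambda}=o(uh)$. Changing measure on both sides, we obtain
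$$d\,\mathbb Eg(\eta)=c\,\mathbb Eg\big(\log(\lambda L)/\Lambda\big)+o(uh).$$
Put $W_i=\log\ell_i\,\mathbf 1\{\ell_i<2\}$. By (2.1),
$$\frac{\log(\lambda L)}\Lambda=\sum_i\eta_i-h+\frac R\Lambda,\qquad R=\sum_iW_i-\log Z.$$
We bound the effect of $R$ separately on two events.

*No child is large.* We have $d\,\mathbb EW_i^2=d\,\mathbb E_0[\ell\log^2\ell;\ell<2]\le Cu$. Since $\mathbb E_0\ell=1$,
$$\mathbb EW_i=\mathbb E_0[\psi(\ell);\ell<2]-\mathbb E_0[\ell-1;\ell\ge2],$$
so $d\,|\mathbb EW_i|\le Cu$. As $u$ is bounded and $\mathbb EN^2\le Cd^2$, it follows that $\mathbb E(\sum W_i)^2\le Cu$.

By Jensen's inequality, $\log Z\ge\frac1q\sum_b\sum_i\log\ell_i(b)$. Hence $\mathbb E_\otimes\chi(Z)=-\mathbb E_\otimes\log Z\le u$. Write $\log^-x=\max(0,-\log x)$. By (2.2),
$$\mathbb E(\log^-Z)^2=\mathbb E_\otimes[Z\log^2Z;Z<1]\le Cu.$$
Thus $\mathbb E(R^+)^2\le Cu$. If no child is large, $g$ vanishes unless $R>\delta\Lambda$. So this event contributes at most $Cu/\Lambda^2=o(uh)$.

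*Some child $j$ is large.* The numbers $\ell_j(b)/q$ sum to one over $b$. Jensen's inequality with these weights gives
$$R^+\le\sum_{i\ne j}|W_i|+\sum_b\frac{\ell_j(b)}q\sum_{i\ne j}\log^-\ell_i(b).$$
All $\ell_i(b)$ are at least $1-\lambda\ge1/C$. Therefore, for every $b$,
$$\mathbb E|W_i|+\mathbb E\log^-\ell_i(b)\le C\,\mathbb E_0|\ell-1|\le C\lambda\vartheta.$$
For the second term we wrote the density $\ell_i(1)$ as $1+(\ell_i(1)-1)$. The last step is Lemma 2.1(ii).

Condition on $N$ and $\ell_j(\cdot)$, and sum over $j$. This gives
$$\mathbb E[R^+;\ \text{some child is large}]\le C\,\mathbb EN^2\cdot\lambda\vartheta\cdot\frac ud\le C\vartheta u.$$
As $g$ is monotone and Lipschitz, removing $R$ on this event costs at most $C\vartheta u/\Lambda=o(uh)$. ∎

**Proof of Proposition 2.6.** Pass to a subsequence along which $\nu_q$ converges weakly, and let $\nu$ be the restriction of the limit to $(0,1]$. By Lemma 2.7, $\nu\ne0$. Mass of the limit at $0$ plays no role below.

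*Setting (b).* We may assume that $u\to u_0<\infty$.

Suppose first that $u_0=0$. Two children are large with probability $O(u^2)$, so (2.9) gives $\int g\,d\nu\le c\int g(x-h_0)\,d\nu$. This is false for a function $g$ that becomes positive just below the top of the support of $\nu$.

So $u_0>0$. Then $\sum\eta_i$ converges in law to the compound Poisson variable $S$ with Lévy measure $u_0\nu$. Approximating indicators in (2.9), we get
$$\frac{u_0}{c}\,\nu((x,1])\le\mathbb P(S-h_0>x),\qquad0\le x<1.$$
Thus $u_0\nu/c$ has mass at most one. Complete it to a probability measure with an atom at $0$. A sum of Poisson$(c)$ samples from this measure has the law of $S$. So the measure is a nonzero subsolution of (1.2).

*Setting (a).* We may assume that
$$\frac uh\cdot\frac{\mathbb EN(N-1)}{2d^2}\to\kappa\in[0,\infty).$$
Put $g_h=g(\cdot-h)$. The expected number of triples of large children is $O(u^3)$. Hence
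$$\mathbb Eg_h\Big(\sum\eta_i\Big)=d\,\mathbb Eg_h(\eta)+\frac{\mathbb EN(N-1)}2\,\mathbb E\big[g_h(\eta_1+\eta_2)-g_h(\eta_1)-g_h(\eta_2)\big]+O(u^3).$$
Insert this into (2.9), divide by $uh$ and pass to the limit. We obtain
$$\int(g'-rg)\,d\nu\le\kappa\iint\big(g(x+y)-g(x)-g(y)\big)\,d\nu(x)\,d\nu(y), \tag{2.10}$$
where $g'(1)$ is the left derivative.

Suppose that $\kappa=0$. Take $g(x)=((x\wedge1-\delta)^+)^j$ with $j>r+1$. Then $g'\ge jg$ on $(0,1]$, so $\nu((\delta,1])=0$ for all $\delta$. This is impossible, and hence $\kappa>0$.

Next drop $g'\ge0$ from (2.10) and let $g$ increase to $\mathbf 1_{(0,\infty)}$. This gives $\kappa\,\nu((0,1])\le r$. So we may let $X$ have law $\kappa\nu/r$ on $(0,1]$, with the remaining mass at $0$. With $Y=(X_1+X_2)\wedge1$, inequality (2.10) becomes
$$\mathbb Eg'(X)\le r\big(\mathbb Eg(Y)-\mathbb Eg(X)\big).$$
Given $f\in\mathcal G$, take $g(x)=\mathbb Ef(x\wedge1-\tau)$. Then $g\in\mathcal G$, and $g'=r(f-g)$ on $(-\infty,1]$. It follows that $\mathbb Ef(X)\le\mathbb Ef(Y-\tau)$. So $X$ is a nonzero subsolution of (2.4). ∎

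**Proof of Theorem 1.1(a) and (b).** By monotonicity in $\lambda$, it suffices to treat the two settings above.

For (a), if $r<\gamma$, then Proposition 2.6 and Lemma 2.2 exclude reconstruction for large $q$. If $r>\gamma$, take $h=(1+\varepsilon)\log d/\log(q/d)$ with $r/(1+\varepsilon)>\gamma$. Lemma 2.3 gives $\mathbb E\xi\ge1/(C\log q)$, and Proposition 2.5 applies.

For (b), if $1<c<c_*(h_0)$, then Proposition 2.6 excludes reconstruction for large $q$. For $c\le1$ it is excluded by Lemma 2.1(i). Now let $c>c_*(h_0)$. The law of $B$ converges to Poisson$(c)$ in total variation. By Lemma 2.4, there is $h'>h_0$ for which the mean of the maximal solution stays bounded away from zero. Proposition 2.5 applies again. ∎

### 2.4 Large degrees

**Proof of Theorem 1.1(c).** The lower bound on $\lambda_c$ is Lemma 2.1(iii), since $\psi(q)\sim q\log q$.

For the upper bound, put $y=q\lambda$ and suppose that $d\,\psi(1+y)=(1+\varepsilon)q\log q$. Then $y\le q^{o(1)}$. Choose $\delta>0$ with $(1-2\delta)^2(1+\varepsilon)>1$.

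Starting from the true spins at level $n$, let each vertex guess the most frequent guess among its children, with ties broken uniformly. By symmetry, a guess is the output of a Potts channel with some parameter $s$. We show that, for large $q$, the property $s\ge1-\delta$ passes from the children to the parent.

Condition on $N$, which is $(1+o(1))d$ with high probability, and put $t=\frac Nq(1+(1-2\delta)y)$. Each child votes for a given wrong colour with probability at most $1/q$. By Chernoff's bound, the probability that some wrong colour gets at least $t$ votes is at most
$$q\exp\Big(-\frac Nq\psi(1+(1-2\delta)y)\Big)\le q\exp\Big(-\frac Nq(1-2\delta)^2\psi(1+y)\Big)\to0.$$

The number of correct votes has mean at least $t+\delta Ny/(2q)$ and variance at most $N(1+y)/q$. Since $\psi(1+y)\le C\frac{y^2}{1+y}\log(2+y)$, we have
$$\frac{Ny^2}{q(1+y)}\ge\frac{\log q}{C\log(2+y)}\to\infty.$$
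By Chebyshev's inequality, the correct colour gets more than $t$ votes with high probability. So the parent guesses correctly with probability $1-o(1)$, uniformly in $n$. ∎

### 2.5 Random graphs

**Proof of Theorem 1.2.** Fix $t$ strictly between $\varrho(c)$ and $1/(1-\alpha)$, so that $t>1$. Each class spans an Erdős–Rényi graph of mean degree $d\lambda+d(1-\lambda)/q$, which tends to $c$. We fix a large $q$ and let $n\to\infty$.

*The case $\varrho(c)>t>1/(1-\alpha)$.* With high probability there is a nonempty set $S$ with $|S|\le2n/q$ and $e(S)\ge t|S|$, namely a densest subset of a class. Choose any such $S$, using only the graph. Since $t>1$, the usual first moment bound for small sets gives $|S|\ge\varepsilon n$, for some $\varepsilon=\varepsilon(q,d)>0$.

Consider a set of size $s$ that meets every class in at most $2s/q$ points. It spans at most $2ds^2/n$ edges on average. So the expected number of such sets with $s\le2n/q$ and at least $ts$ edges is at most
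$$\Big(\frac{en}s\Big)^s\Big(\frac{2eds}n\Big)^{ts}\le\big(Cq^{1-t}d^t\big)^s\le2^{-s}.$$
Hence, with high probability, $S$ has more than $2|S|/q$ points in some class. Give $S$ a single label, and label all other vertices at random. After a permutation, the fraction of correct labels is at least $(1+\varepsilon)/q-o(1)$.

*The case $\varrho(c)<t<1/(1-\alpha)$.* Call a labelling *balanced* if its class sizes are within $n^{2/3}$ of $n/q$. Let $\mathcal E$ be the event that $\sigma$ is balanced and that every subset $S$ of a class has $e(S)\le t|S|$. This event has probability tending to one.

For a labelling $\sigma'$, let $\mathcal L_{\sigma'}$ be the density of the graph law given $\sigma'$, relative to $G(n,d/n)$. Fix balanced $\sigma$ and $\sigma'$. Put $S_{ab}=\{v:\sigma_v=a,\ \sigma'_v=b\}$ and $y_{ab}=q^2|S_{ab}|/n$. Multiplying over pairs of vertices gives
$$\mathbb E[\mathcal L_{\sigma'}\mid\sigma]\le\exp\Big(\frac n{q^2}\sum_{a,b}\frac{d\lambda^2}2(y_{ab}-1)^2+o(n)\Big).$$

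On $\mathcal E$ we may insert the factor $x^{t|S_{ab}|-e(S_{ab})}\ge1$, with $x=\lambda y_{ab}$, for each block with $y_{ab}>1/\lambda$. The expectation still factorizes over pairs. The factor of a pair inside such a block decreases by at least $\frac dn(q\lambda)^2(1-1/x)$. So, writing $y=y_{ab}$, the term of this block in the sum is replaced by at most
$$\frac{d\lambda^2}2\big((y-1)^2-y^2(1-1/x)\big)+ty\log x\le\frac{d\lambda}2y+ty\log(\lambda y).$$
Here $1/\lambda<y\le q+o(1)$, and $t\log(\lambda q)/\log q\to t(1-\alpha)<1$. So for large $q$ the last expression is at most $(1-\delta)\psi(y)$, for a fixed $\delta\in(0,\frac12)$.

For $y\le1/\lambda$ we use that $(y-1)^2/\psi(y)$ is increasing. This gives
$$\frac{d\lambda^2}2(y-1)^2\le\frac{d}{\psi(1/\lambda)}\,\psi(y)\le\frac12\psi(y).$$

A uniform $\sigma'$ has a given matrix $(y_{ab})$ with probability at most $\exp(-\frac n{q^2}\sum\psi(y_{ab})+o(n))$. There are only polynomially many such matrices. Let $\mathcal A$ be the set of balanced $\sigma'$ with $\sum\psi(y_{ab})\ge\varepsilon$. We conclude that
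$$\mathbb E\Big[\mathbf 1_{\mathcal E}\;q^{-n}\sum_{\sigma'\in\mathcal A}\mathcal L_{\sigma'}\Big]\le\exp\big(-\delta\varepsilon n/q^2+o(n)\big).$$

The full average $q^{-n}\sum_{\sigma'}\mathcal L_{\sigma'}$ is the density of the block model relative to $G(n,d/n)$. Under the block model it is smaller than $e^{-\sqrt n}$ with probability at most $e^{-\sqrt n}$. A posterior sample $\sigma'$ is balanced with high probability. For such a sample, therefore, $y_{ab}\to1$ in probability for all $a,b$.

Put $K_{uv}=\mathbb P(\sigma_u=\sigma_v\mid\text{graph})-1/q$. The last statement implies $n^{-2}\,\mathbb E\sum_{u,v}K_{uv}^2\to0$. Given any estimator $\hat\sigma$, let $n_{ab}$ count the vertices with $\hat\sigma_v=a$ and $\sigma_v=b$, and put $n_a=\sum_bn_{ab}$. Then
$$\mathbb E\sum_{a,b}\Big(n_{ab}-\frac{n_a}q\Big)^2=\mathbb E\sum_{u,v}\mathbf 1\{\hat\sigma_u=\hat\sigma_v\}K_{uv}=o(n^2).$$
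So weak recovery is impossible. ∎

We finish with some numbers and with what remains open. When $1/(1-\alpha)$ is an integer $k$, the threshold in Theorem 1.2 is the threshold for $k$-orientability of a random graph [4]. Table 1 compares the resulting constants. The Kesten–Stigum value $d\lambda=\sqrt d$ tends to infinity in all three cases.

| $\alpha$ | entropy bound, Lemma 2.1(iii) | purity, Theorem 1.1 | weak recovery, Theorem 1.2 |
|---|---|---|---|
| $1/2$ | 2 | 3.351 | 3.588 |
| $2/3$ | 3 | 5.149 | 5.755 |
| $3/4$ | 4 | 6.799 | 7.843 |

*Table 1. Limiting critical values of $d\lambda$ for $d=q^{\alpha+o(1)}$.*

Our results are asymptotic in $q$ and concern the ferromagnet. The small parameter is $1/\log q$, so they do not replace the simulations of [14] for small $q$. The proof of Theorem 1.2 also needs $d\to\infty$. Its formula suggests the following for bounded degree, which we have not proved.

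**Conjecture 2.9.** *For fixed $d>1$ and $q\to\infty$, the weak recovery threshold of the block model satisfies $\varrho(d\lambda)-1\sim\log d/\log q$.*
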